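\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sY}{\mathsf{Y}}
\newcommand{\sT}{\mathsf{T}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{teo}[prop]{Theorem}
\newtheorem*{teosin}{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lema}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{ob}{Remark}

\title[Isoperimetric regions in projective spaces]{Isoperimetric regions and stable hypersurfaces in complex and quaternionic projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
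We prove that geodesic balls are the only solutions of the isoperimetric problem in $\C P^n$ and $\HH P^n$ for all volumes up to $0.23$ times the total volume, in every dimension $n\geq 3$. This yields sharp lower bounds for the volume of tubes around arbitrary sets. The main step is a classification of the stable hypersurfaces whose constant mean curvature exceeds an explicit threshold, which is optimal for $n\geq 4$.
\end{abstract}

\maketitle
\tablecontents

\section{Introduction}

Given a closed subset $A$ of a riemannian manifold, let $A_t$ be the \emph{tube} of points at distance at most $t$ from $A$. If $A$ has positive reach in the complex projective space $\C P^n$ and $t$ is small, then
\begin{equation}\label{eq:tube}
\vol(A_t)=\sum_{j=0}^{2n}\sin^{2n-j}(t)\cos^j(t)\,\sigma_{j,0}(A),
\end{equation}
where the $\sigma_{j,0}$ are isometry invariant valuations. This version of the classical formulas of Weyl and Gray is due to Bernig, Fu and Solanes \cite{bfs}. It was extended from the volume to every invariant valuation by Solanes and Trillo \cite{st}.

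It is natural to ask which sets of a given volume make \eqref{eq:tube} smallest. To first order in $t$ this is the \emph{isoperimetric problem}. In real space forms the solutions are geodesic balls, and the same statement for the noncompact rank one symmetric spaces is the subject of a recent preprint of Kalaj \cite{kalaj}. In projective spaces, balls have to compete with tubes around projective subspaces. A conjecture that goes back to Berger \cite{berger} predicts that the solutions in $\C P^n$ are, as the volume increases, balls, tubes around $\C P^1$, tubes around $\C P^2$, and so on.

Real projective spaces were treated by Ritor\'e and Ros \cite{rr} in dimension three and by Viana \cite{viana} in general. Through the Hopf fibration, the real problem gives information on $\C P^n$ and $\HH P^n$ only at the volumes where its solution happens to be a union of fibers. This never occurs for small volumes. The stability of tubes in these spaces was studied by Barbosa, do Carmo and Eschenburg \cite{bce}. Perturbation arguments show that balls are optimal below some volume, which is not explicit and depends on the dimension (cf.\ \cite{mj,nardulli}, and \cite{go} for a recent application). We are not aware of any effective version of this fact for $n\geq3$.

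\bigskip
In this paper we solve the problem on a range of volumes that does not depend on the dimension. Throughout, $\K$ stands for $\C$ or $\HH$, we put $d=\dim_\R\K$, and $\K P^n$ has sectional curvatures between $1$ and $4$.

\begin{teosin}
Let $n\geq3$, and let $\Omega\subset\K P^n$ be a set of finite perimeter with
\[
0<\vol(\Omega)\leq 0.23\,\vol(\K P^n).
\]
Then the perimeter of $\Omega$ is at least that of a geodesic ball of the same volume. Equality holds only if $\Omega$ is a geodesic ball up to a null set.
\end{teosin}

Taking complements, this also solves the problem for volume fractions of at least $0.77$. The statement becomes false in $\C P^n$ for large $n$ if $0.23$ is replaced by $0.41$. We do not settle the intermediate volumes, so Berger's conjecture as a whole remains open. In terms of radii, the theorem covers all balls of radius up to $\pi/2-O(n^{-1/2})$. In this range it provides the sharp lower bound for the volume of tubes (Corollary \ref{cor:tubes}).

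The boundary of an isoperimetric region has constant mean curvature and is \emph{stable}; i.e.\ it minimizes area to second order under volume preserving deformations. We deduce the previous theorem from the following classification, where $H$ is the sum of the principal curvatures.

\begin{teosin}
Let $n\geq3$. Every closed, two-sided, stable hypersurface immersed in $\K P^n$ with constant mean curvature
\begin{equation}\label{eq:Hstar}
|H|>H_*:=2\max\left\{1,\ \sqrt{\frac{d(n-1)-1}{2d+1}}\right\}
\end{equation}
is a geodesic sphere. For $n\geq4$ this is optimal, since there is a stable tube around $\K P^1$ with mean curvature $H_*$.
\end{teosin}

We prove this in a form that allows for the singularities of isoperimetric boundaries (Theorem \ref{teo:stable}).

\medskip
The argument goes as follows. We lift the hypersurface to the unit sphere of $\K^{n+1}$, and we consider the second moments $X,Y,S$ of its position vector $x$ and its unit normal $\nu$. Test functions that are quadratic in $x$ and $\nu$ were used in real projective space by do Carmo, Ritor\'e and Ros \cite{crr} and by Viana \cite{viana}. We borrow these functions, but none of the results of those papers. They do not descend to $\K P^n$, so we average them along the Hopf fibers. It turns out that this changes the second variation by a perfect square with the favorable sign (Proposition \ref{prop:square}). Stability thus becomes a system of inequalities for $X,Y,S$.

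For a tube around $\K P^k$, the matrix $S$ has $k+1$ negative eigenvalues. We show that a stable hypersurface with $H>0$ and a single negative eigenvalue is a geodesic sphere. To rule out a second one, we encode the moments in a probability measure on the real line, which has two atoms in the case of a tube. The stability inequalities then constrain the first three moments of this measure, and they lead to the threshold \eqref{eq:Hstar}.

The same measure gives a sharp lower bound for the mean square of the second fundamental form. In the last section we turn this bound into a differential inequality for the isoperimetric profile, which shows that \eqref{eq:Hstar} holds up to volume fraction $0.23$.

\section{Background}

\subsection{Hypersurfaces in projective spaces}
We fix $n\geq3$ and put
\[
N=d(n+1)-1,\qquad m=N-1,\qquad q=N-d=dn-1.
\]
Let $J_0=I,J_1,\dots,J_{d-1}$ be the scalar multiplications by $1,i$ (resp.\ $1,i,j,k$) on $\K^{n+1}=\R^{N+1}$. A real matrix is \emph{$\K$-linear} if it commutes with all the $J_a$. Inner products and traces are always real, and $\langle U,V\rangle=\tr(UV^T)$. The eigenvalues of a symmetric $\K$-linear matrix are counted over $\K$, so there are $n+1$ of them.

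Let $\Sigma$ be a hypersurface of finite area immersed in $\K P^n$, with a unit normal field and constant mean curvature $H$. Its lift $\tilde\Sigma$ by the Hopf fibration $S^N\to\K P^n$ has dimension $m$ and the same mean curvature. We denote by $x,\nu\colon\tilde\Sigma\to\R^{N+1}$ its position vector and unit normal, and by $B=d\nu$ its shape operator, extended by zero on $x$ and $\nu$. Thus $H=\tr B$ and
\begin{equation}\label{eq:laplace}
\Delta x=-mx-H\nu,\qquad \Delta\nu=-Hx-|B|^2\nu.
\end{equation}
For $a\geq1$ the vector fields $J_ax$ and $\xi_a:=J_a\nu$ are orthonormal and tangent to $\tilde\Sigma$. They satisfy
\begin{equation}\label{eq:xi}
BJ_ax=\xi_a,\qquad \operatorname{div}\xi_a=\tr(J_aB)=0.
\end{equation}
In particular $|B|^2$ exceeds the squared norm of the shape operator of $\Sigma$ by $2(d-1)$, so
\begin{equation}\label{eq:cs}
|B|^2\geq \frac{H^2}{q}+2(d-1).
\end{equation}

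We identify functions on $\Sigma$ with \emph{invariant} functions on $\tilde\Sigma$; i.e.\ those that are constant along the fibers. The mean value over $\tilde\Sigma$ is denoted by $\E$. Up to a positive factor, the index form of $\Sigma$ is
\[
Q(f)=\E\left[|\nabla f|^2-(|B|^2+m)f^2\right].
\]
For matrix-valued functions, $Q$ is summed over the entries. We will also use
\[
L=\Delta+|B|^2+m,\qquad w=\E|B|^2-m.
\]

\begin{defi}[Stable hypersurface]\label{def:stable}
We say that $\Sigma$ as above is \emph{stable} if
\begin{enumerate}[i)]
\item $Q(f)\geq0$ for every compactly supported Lipschitz function on $\Sigma$ with $\E f=0$, and
\item there are compactly supported Lipschitz functions $0\leq\chi_j\leq1$ on $\Sigma$ such that $\chi_j\to1$ almost everywhere and $\E|\nabla\chi_j|^2\to0$.
\end{enumerate}
\end{defi}

Condition $ii)$ is trivial for closed hypersurfaces. In general it lets us work as in the closed case.

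\begin{lema}\label{lema:cutoff}
If $\Sigma$ is stable, then it is connected and $|B|\in L^2$. Moreover $Q(f)\geq0$ for every bounded smooth invariant $f$ with $\nabla f\in L^2$ and $\E f=0$. Finally, $\E\operatorname{div}Z=0$ for every smooth vector field $Z\in L^2$ on $\tilde\Sigma$ with $\operatorname{div}Z\in L^1$.
\end{lema}

\begin{proof}
Fix $\phi\in C_c^\infty(\Sigma)$ with $\E\phi=1$, and put $f_j=\chi_jf-\E(\chi_jf)\phi$. Then $Q(f_j)\geq0$. For $f=1$, Fatou's lemma gives $|B|\in L^2$. For $f$ as in the statement, it follows that $Q(f_j)\to Q(f)$. Locally constant functions now show that $\Sigma$ is connected. The last claim follows from $\E\operatorname{div}(\chi_jZ)=0$.
\end{proof}

In particular, we can integrate by parts with polynomials in $x$ and $\nu$.

\subsection{Tubes around subspaces}\label{subsec:tubes}
The boundary of the tube of radius $r$ around $\K P^k$ lifts to $S^p(\cos r)\times S^{p'}(\sin r)$, where $p=d(k+1)-1$ and $p'=d(n-k)-1$. With respect to the outer normal, the principal curvatures of the lift are $-\tan r$ and $\cot r$. Hence
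\begin{equation}\label{eq:tubes}
\begin{split}
H&=p'\cot r-p\tan r,\\
|B|^2+m&=\frac{p}{\cos^2r}+\frac{p'}{\sin^2r}=2m+H(\cot r-\tan r)=-\frac{dH}{dr}.
\end{split}
\end{equation}

Invariant functions are even. The lowest nonconstant even harmonics on the product have bidegree $(1,1)$, $(2,0)$ or $(0,2)$, with respective eigenvalues $|B|^2+m$, $2(p+1)/\cos^2r$ and $2(p'+1)/\sin^2r$. Therefore the tube is stable if
\[
\frac{p'}{p+2}\leq\tan^2r\leq\frac{p'+2}{p}
\]
(cf.\ \cite{bce}). At the lower end of this interval $H=2\tan r$. For $k=1$ and $n\geq4$ this value is $H_*$, which proves the optimality claimed in the introduction.

The case $k=0$, where $p=d-1$ and $p'=q$, corresponds to the geodesic ball $\mathbb B_r$. We denote by $W(H)$ the value of $|B|^2+m$ for the geodesic sphere with mean curvature $H$.

\subsection{Isoperimetric regions}
From now on, volumes and perimeters are divided by $\vol(\K P^n)$. The \emph{isoperimetric profile} $\mathcal I(v)$ is the least perimeter of a set of volume $v\in(0,1)$, and the minimizers are called \emph{isoperimetric regions}. We will use the following standard facts (see \cite{morgan} for regularity, \cite[Lemma 3.1]{mr} for the cutoff functions, and \cite{bayle} for the profile).

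\begin{prop}\label{prop:profile}
Isoperimetric regions exist for every $v\in(0,1)$. Their boundary is smooth outside a closed set of Hausdorff dimension at most $dn-8$, and its regular part is stable in the sense of Definition \ref{def:stable}. The function $\mathcal I$ is strictly concave, and $\mathcal I(1-v)=\mathcal I(v)$. For every isoperimetric region of volume $v$, oriented by the outer normal,
\[
\mathcal I'_+(v)\leq H\leq\mathcal I'_-(v).
\]
If $\mathcal I$ is twice differentiable at $v$, then also $\mathcal I(v)\,\mathcal I''(v)\leq-(2m+w)$.
\end{prop}

\section{Moments of stable hypersurfaces}

In this section and the next one, $\Sigma$ is a stable hypersurface with $H>0$.

\subsection{The moment matrices}
Consider the matrix-valued functions
\[
\sX=xx^T,\qquad \sY=\nu\nu^T,\qquad \sT=x\nu^T+\nu x^T,\qquad \Pi=I-\sX-\sY,
\]
and the \emph{moments}
\[
X=\E\,xx^T,\qquad Y=\E\,\nu\nu^T,\qquad S=\E\,\nu x^T.
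\]
The moments are $\K$-linear, and $\tr X=\tr Y=1$, $\tr S=0$.

\begin{lema}\label{lema:moments}
The matrix $S$ is symmetric, $Y$ is positive definite, and $X\geq SY^{-1}S$. Moreover
\begin{align}
NX+Y+HS&=I,\label{eq:linear}\\
\E\left[(|B|^2+m)\sT\right]&=4mS+2H(Y-X).\label{eq:WT}
\end{align}
\end{lema}

\begin{proof}
Integrating by parts and using \eqref{eq:laplace} gives $\E\Pi=-\E(\Delta x)x^T=mX+HS$. This is \eqref{eq:linear}, and it shows that $S$ is symmetric. In the same way, \eqref{eq:WT} follows from $\E(\Delta\nu)x^T=\E\,\nu(\Delta x)^T$.

Suppose that $\langle u,\nu\rangle\equiv0$ for a vector $u$. Then $\langle u,x\rangle\equiv0$ by \eqref{eq:laplace}. Hence $u$ is also orthogonal to the tangent spaces, and $u=0$. Thus $Y>0$. Finally, $X-SY^{-1}S$ is the second moment of $x-SY^{-1}\nu$.
\end{proof}

\subsection{The second variation}
For a real matrix $U$ we put
\[
\widehat U=\sum_{a=0}^{d-1}J_aUJ_a^T.
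\]
This is $d$ times the orthogonal projection of $U$ onto the $\K$-linear matrices. Hence $\widehat\sX,\widehat\sY,\widehat\sT$ are invariant functions, and their mean values are $dX,dY,2dS$.

\begin{prop}\label{prop:square}
Let $\epsilon\in\R$, let $F$ be a constant $\K$-linear matrix, and put $\Phi=\epsilon\widehat\sX-\widehat\sY+F\widehat\sT$. Then
\begin{equation}\label{eq:square}
\begin{split}
\frac1dQ(\Phi)={}&(1-\epsilon^2)w+4H\tr\left(F(\epsilon X-Y)+FSF^T\right)\\
&-2\sum_{a=1}^{d-1}\E\left|B\xi_a-\epsilon J_ax-2F\xi_a\right|^2.
\end{split}
\end{equation}
\end{prop}

\begin{proof}
By \eqref{eq:laplace} we have
\begin{equation}\label{eq:L}
\begin{split}
L\sX&=(|B|^2-m)\sX-H\sT+2\Pi,\\
L\sY&=(m-|B|^2)\sY-H\sT+2B^2,\\
L\sT&=-2H(\sX+\sY)+4B.
\end{split}
\end{equation}
The symmetric bilinear form associated with $Q$ satisfies $Q(\widehat U,\widehat V)=-d\,\E\langle LU,\widehat V\rangle$. Using \eqref{eq:xi} and \eqref{eq:L}, and summing over $a\geq1$, we find
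\begin{align*}
\langle L\sX,\widehat\sX\rangle&=|B|^2-m+2(d-1),\\
\langle L\sX,\widehat\sY\rangle&=2(d-1)=2\textstyle\sum\langle B\xi_a,J_ax\rangle,\\
\langle L\sY,\widehat\sY\rangle&=m-|B|^2+2\textstyle\sum|B\xi_a|^2,\\
\langle FL\sT,\widehat\sX\rangle&=-2H\langle Fx,x\rangle+4\textstyle\sum\langle F\xi_a,J_ax\rangle,\\
\langle FL\sT,\widehat\sY\rangle&=-2H\langle F\nu,\nu\rangle+4\textstyle\sum\langle FB\xi_a,\xi_a\rangle,\\
\langle FL\sT,F\widehat\sT\rangle&=-4H\langle Fx,F\nu\rangle+4\textstyle\sum\left(\langle FB\xi_a,FJ_ax\rangle+|F\xi_a|^2\right).
\end{align*}
Since $F$ commutes with $J_a$, differentiation along $\xi_a$ gives
\begin{align*}
\xi_a\langle F\nu,J_a\nu\rangle&=\langle FB\xi_a,\xi_a\rangle-\langle F\xi_a,B\xi_a\rangle,\\
\xi_a\langle F\nu,FJ_ax\rangle&=\langle FB\xi_a,FJ_ax\rangle-|F\xi_a|^2.
\end{align*}
Both expressions have mean zero, because $\operatorname{div}\xi_a=0$. After taking means, the last two sums in the list can thus be replaced by $4\sum\langle F\xi_a,B\xi_a\rangle$ and $8\sum|F\xi_a|^2$. Collecting terms yields \eqref{eq:square}.
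\end{proof}

\begin{cor}\label{cor:ineq}
We have
\begin{equation}\label{eq:lower}
w\geq H\tr(YS^{-1}Y),
\end{equation}
the matrix $S$ being invertible. Moreover, for every $u\in\K^{n+1}$,
\begin{equation}\label{eq:upper}
d(2m-w)|Su|^2+2dH\langle(Y-X)u,Su\rangle+H\langle Su,u\rangle\geq2(d-1)\langle Yu,u\rangle.
\end{equation}
\end{cor}

\begin{proof}
The part of \eqref{eq:square} that is quadratic in $F$ reads
\[
Q(F\widehat\sT)=4d\tr\left(F(HS-2(d-1)Y)F^T\right).
\]
The mean value of $F\widehat\sT$ is $C=2dFS$. By stability and \eqref{eq:WT},
\[
0\leq Q(F\widehat\sT-C)=Q(F\widehat\sT)+2d\left\langle C,F(4mS+2H(Y-X))\right\rangle-(2m+w)|C|^2.
\]
Taking for $F$ the orthogonal projection onto the $\K$-line through $u$ gives \eqref{eq:upper}. Since $Y>0$ and $d\geq2$, it follows that $S$ is invertible.

Now take $\epsilon=0$ and $F=\frac12YS^{-1}$. Then $\E\Phi=0$, and \eqref{eq:square} gives \eqref{eq:lower}.
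\end{proof}

\subsection{A characterization of geodesic spheres}
As $S$ is invertible and traceless, it has at least one negative eigenvalue.

\begin{prop}\label{prop:one}
If $S$ has exactly one negative eigenvalue, then $\Sigma$ is immersed onto an open subset of a geodesic sphere, and its normal points away from the center.
\end{prop}

\begin{proof}
Let $s_0<0<s_1,\dots,s_n$ be the eigenvalues of $S$, and split $\K^{n+1}$ into corresponding orthogonal $\K$-lines. Since $\tr S=0$, we have $s_j<|s_0|$ for all $j\geq1$. The diagonal blocks of a symmetric $\K$-linear matrix are real scalars, so we can choose $\alpha\in\R$ such that the block $\Psi_{00}$ of
\[
\Psi=X-Y+\alpha S
\]
vanishes. Since $X-Y$ and $S$ are traceless,
\begin{align*}
\tr\left((X-Y)S^{-1}(X-Y)\right)&=\tr(\Psi S^{-1}\Psi)\\
&=\sum_{j\geq1}\left(\frac1{s_j}-\frac1{|s_0|}\right)|\Psi_{0j}|^2+\sum_{i,j\geq1}\frac{|\Psi_{ij}|^2}{s_j}.
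\end{align*}
This is positive unless $\Psi=0$.

Take $\epsilon=1$ and $F=\frac12(Y-X)S^{-1}$ in Proposition \ref{prop:square}. Then $\E\Phi=0$ and
\[
0\leq\frac1dQ(\Phi)=-H\tr(\Psi S^{-1}\Psi)-2\sum_{a\geq1}\E|B\xi_a-J_ax-2F\xi_a|^2.
\]
Hence $Q(\Phi)=0$, $\Psi=0$, $F=\frac\alpha2I$, and
\begin{equation}\label{eq:hopf}
B\xi_a=J_ax+\alpha\xi_a,\qquad a\geq1.
\end{equation}

Each entry of $\Phi$ minimizes $Q$ among the invariant functions of mean zero, so $C=L\Phi$ is a constant matrix. It is traceless because $\Phi$ is. By \eqref{eq:L},
\[
C=(|B|^2-m-\alpha H)(\widehat\sX+\widehat\sY)+2\widehat U,\qquad U:=\Pi+\alpha B-B^2.
\]
By \eqref{eq:xi} and \eqref{eq:hopf}, $U$ vanishes on the $\K$-span of $x$ and $\nu$. Thus $x$ and $\nu$ are eigenvectors of $C$ with eigenvalue $|B|^2-m-\alpha H$, which is constant by continuity. Its eigenspace contains $x$, $\nu$ and the tangent spaces, so $C$ is a multiple of the identity. Therefore $C=0$, and $\tr U=m+\alpha H-|B|^2=0$.

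Let $D$ be the orthogonal complement of the $\K$-span of $x$ and $\nu$. It is invariant under $B$ and $J=J_1$. Put $B'=(B-\frac\alpha2I)|_D$ and $\beta=1+\frac{\alpha^2}4$, so that $U|_D=\beta I-B'^2$. By \eqref{eq:hopf}, the $1$-form
\[
\langle J\nu,d\nu\rangle-\alpha\langle J\nu,dx\rangle-\langle Jx,dx\rangle
\]
vanishes on $\tilde\Sigma$. Restricting its differential to $D$ gives $B'JB'=\beta J$. Hence the eigenvalues of $B'^2$ have geometric mean $\beta$. Since $\tr U=0$, their arithmetic mean is also $\beta$. It follows that $U=0$.

The principal curvatures of the connected hypersurface $\tilde\Sigma$ are thus the two roots $-c<0$ and $1/c$ of $k^2-\alpha k-1$. By Cartan's classification \cite{cartan}, it lies in a product of two round spheres. In other words $\nu=Rx$, where $R$ is a constant symmetric matrix with eigenvalues $-c$ and $1/c$. Since $\tilde\Sigma$ is invariant and spans $\K^{n+1}$, the matrix $R$ is $\K$-linear and $X>0$. Finally $S=RX=XR$, so the $(-c)$-eigenspace of $R$ is a $\K$-line. This line is the center of the sphere.
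\end{proof}

When $H$ is very large, the hypothesis of the previous proposition is easy to check.

\begin{lema}\label{lema:large}
If $H^2\geq q(q+1)$, then $S$ has exactly one negative eigenvalue.
\end{lema}

\begin{proof}
Suppose there are two. Since $\tr X=1$, we can find a unit vector $u$ with
\[
Su=-\sigma u,\qquad \sigma>0,\qquad \xi:=\langle Xu,u\rangle\leq\frac1{2d}.
\]
Put $\eta=\langle Yu,u\rangle\in(0,1]$. We have $\sigma^2\leq\xi\eta$ by the Cauchy--Schwarz inequality, and $H\sigma=N\xi+\eta-1$ by \eqref{eq:linear}. Dividing \eqref{eq:upper} by $d\sigma^2$, we get
\begin{align*}
w&\leq2m-\frac{H(1-2d\xi)}{d\sigma}-\frac{2H\sigma}{\xi}-\frac{2(d-1)}{d\xi}\\
&=2-\frac{2\eta}\xi+\frac{1-2d\xi}{d\xi}\left(2-\frac{H\xi}\sigma\right).
\end{align*}
From $H\sigma\leq N\xi$ we obtain $H\xi/\sigma\geq H^2/N\geq2$, and so $w<2$. On the other hand, \eqref{eq:cs} gives $w\geq q+1+2(d-1)-m=d$, a contradiction.
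\end{proof}

\section{A one-dimensional model}

Next we consider the range $0<H^2<q(q+1)$. The difficulty is that $X,Y,S$ need not commute. We get around it by diagonalizing $S$ with respect to $Y$.

\subsection{The measure associated with a hypersurface}
Let $e_0,\dots,e_n$ be a $\K$-orthonormal basis of eigenvectors of $\tilde S=Y^{-1/2}SY^{-1/2}$. We write the eigenvalues as $1/k_i$, with $k_0\leq\dots\leq k_n$, and we put
\[
\omega_i=\frac{d\,\langle Ye_i,e_i\rangle}{k_i^2}>0.
\]
Then $\sum_i\omega_ik_i^j=\tr(Y\tilde S^{2-j})$. In particular $\sum_i\omega_i=\tr(SY^{-1}S)\leq1$ by Lemma \ref{lema:moments}. Let $\omega$ be the probability measure on $\R$ obtained from $\sum_i\omega_i\delta_{k_i}$ by adding an atom at the origin. Using \eqref{eq:lower}, we have
\begin{equation}\label{eq:three}
\int k\,d\omega=0,\qquad\int k^2\,d\omega=1,\qquad H\int k^3\,d\omega\leq w.
\end{equation}
It follows that, for every $t>0$,
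\begin{align}
\int(1-tk)^2\,d\omega&=1+t^2,\label{eq:mass}\\
\frac H{t^2}\int(k+t)(1-tk)^2\,d\omega&\leq w-H\left(\frac1t-t\right).\label{eq:skew}
\end{align}

\begin{ob}
For a tube of radius $r$, the measure $\omega$ is supported on the two principal curvatures $-\tan r$ and $\cot r$. Both sides of \eqref{eq:skew} then vanish at $t=\tan r$.
\end{ob}

In order to express \eqref{eq:upper} in terms of $\omega$, we set
\[
\lambda=1-\frac{2d}N>0,\qquad \psi(t)=2(d-1)+\frac{\lambda H}t,\qquad K=2m-w+\frac{2H^2}N.
\]

\begin{lema}
If $k_i=-c_i<0$, then
\begin{equation}\label{eq:atom}
\psi(c_i)\leq\omega_i\left(K-2H\Big(1+\frac1N\Big)c_i\right).
\end{equation}
In particular $K>0$.
\end{lema}

\begin{proof}
The vector $u=Y^{-1/2}e_i$ satisfies
\[
Yu=k_iSu,\qquad\langle Yu,u\rangle=1,\qquad\langle Su,u\rangle=\frac1{k_i},\qquad d|Su|^2=\omega_i.
\]
By \eqref{eq:linear} we also have $NXu=u-(H+k_i)Su$. Substituting in \eqref{eq:upper} gives \eqref{eq:atom}.
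\end{proof}

\subsection{The lowest atom}
Let us write
\[
c=-k_0>0,\qquad\tau=\frac Hc,\qquad\Gamma=N-Hc+c^2,
\]
and
\[
E=\frac\Gamma d-1-c^2=\frac{q-Hc-(d-1)c^2}{d}.
\]

\begin{prop}\label{prop:lowest}
Suppose that $0<H^2<q(q+1)$. Then $E\geq0$, $\omega_0\leq d/\Gamma$, and
\begin{equation}\label{eq:sandwich}
0\leq w-H\left(\frac1c-c\right)\leq(2-\tau)E.
\end{equation}
If $k_1<0$, then $E>0$.
\end{prop}

\begin{proof}
The first inequality in \eqref{eq:sandwich} is \eqref{eq:skew} with $t=c$. Writing $\psi(c)=2-\frac{2\tau}N-\frac{2-\tau}d$, one checks that
\[
2m+\frac{2H^2}N-2H\Big(1+\frac1N\Big)c-\psi(c)\frac\Gamma d=H\left(\frac1c-c\right)+(2-\tau)E.
\]
Hence \eqref{eq:atom} for $i=0$ becomes
\begin{equation}\label{eq:atom0}
0\leq w-H\left(\frac1c-c\right)\leq(2-\tau)E-\psi(c)\left(\frac1{\omega_0}-\frac\Gamma d\right).
\end{equation}
By \eqref{eq:mass} we have $1/\omega_0\geq1+c^2$, with strict inequality if $k_1<0$. Therefore
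\[
0\leq(2-\tau+\psi(c))E=2d\left(1-\frac\tau N\right)E,
\]
again strictly if $k_1<0$. If $\tau<N$, this proves both claims about the sign of $E$. If $\tau\geq N$, then $c\leq H/N$ and
\[
Hc+(d-1)c^2\leq\frac{H^2(N+d-1)}{N^2}<\frac{q(N-d+1)(N+d-1)}{N^2}<q,
\]
so $E>0$ in this case as well.

Since $E\geq0$, we have $N+Hk_i+k_i^2\geq N-Hc>0$ for all $i$. By \eqref{eq:linear} and the inequality $X\geq SY^{-1}S$,
\[
Y^{-1}\geq N\tilde S^2+H\tilde S+I>0.
\]
Inversion reverses the order of positive definite matrices, so $\langle Ye_0,e_0\rangle\leq c^2/\Gamma$; i.e.\ $\omega_0\leq d/\Gamma$. Now \eqref{eq:sandwich} follows from \eqref{eq:atom0}.
\end{proof}

As a first consequence, geodesic spheres minimize $\E|B|^2$ among the stable hypersurfaces with a given mean curvature in this range.

\begin{cor}\label{cor:W}
If $0<H^2<q(q+1)$, then $2m+w\geq W(H)$.
\end{cor}

\begin{proof}
Let $r$ be the radius of the geodesic sphere with mean curvature $H$. Then $\tan r$ is the positive root of $q-Ht-(d-1)t^2$, so $E\geq0$ means $c\leq\tan r$. By \eqref{eq:sandwich} we get $w\geq H(\cot r-\tan r)$. It remains to recall \eqref{eq:tubes}.
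\end{proof}

\subsection{Classification of stable hypersurfaces}

\begin{prop}\label{prop:two}
If $H_*^2<H^2<q(q+1)$, then $S$ has exactly one negative eigenvalue.
\end{prop}

\begin{proof}
Put $h=H/2$. The assumption $H>H_*$ means that
\begin{equation}\label{eq:h}
h>1,\qquad(2d+1)h^2>N-2d.
\end{equation}
The matrices $S$ and $\tilde S$ have the same signature. Suppose then that $k_1=-c'<0$, where $c'\leq c$. We will reach a contradiction in three steps.

\medskip
\emph{Step 1.} Let $\rho=d(1+c^2)/\Gamma$. Apart from $\omega_0\delta_{k_0}$, the measure $\omega$ is supported on $[-c',\infty)$. Using \eqref{eq:mass} and $\omega_0\leq d/\Gamma$, we get
\[
\int(k+c)(1-ck)^2\,d\omega\geq(c-c')(1+c^2)(1-\rho)=(c-c')\rho E.
\]
We combine this with \eqref{eq:skew} and \eqref{eq:sandwich}. Since $E>0$, the result is
\begin{equation}\label{eq:step1}
\tau\rho\left(1-\frac{c'}c\right)\leq2-\tau.
\end{equation}
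In particular $\tau\leq2$; i.e.\ $c\geq h$.

\medskip
\emph{Step 2.} We claim that $c+c'<H$. Define $\varepsilon$ by
\[
w=2(1-h^2)-2(1+h^2)\varepsilon.
\]
Using $2(c^2-h^2)=(2-\tau)c(c+h)$, the upper bound in \eqref{eq:sandwich} can be written as
\[
w\leq2(1-h^2)+\frac{2-\tau}d\left(N-2d-(d-1)c^2-(d+2)hc\right).
\]
The last bracket is negative, by $c\geq h$ and \eqref{eq:h}. Hence $\varepsilon\geq0$.

For each $i$ with $k_i=-c_i<0$, put $\rho_i=\omega_i(1+hc_i)^2/(1+h^2)$. Taking $t=h$ in \eqref{eq:mass} and \eqref{eq:skew}, and discarding the contribution of $k\geq0$ to $\int k(1-hk)^2d\omega$, we find
\[
\sum\rho_i\leq1,\qquad\sum\rho_ic_i\geq h(1+\varepsilon).
\]
Consider the positive function
\[
f(t)=\psi(t)\frac{(1+ht)^2}{1+h^2},\qquad t>0.
\]
Multiplying \eqref{eq:atom} by $\rho_i/\omega_i$ and adding up gives
\begin{align*}
f(c)+f(c')&\leq K-4h^2\Big(1+\frac1N\Big)(1+\varepsilon)\\
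&=2\Big(1-\frac2N\Big)(N-h^2)+2\varepsilon\Big(1-h^2-\frac{2h^2}N\Big)\\
&<4d\Big(1-\frac2N\Big)(1+h^2)=2f(h),
\end{align*}
where we used $\varepsilon\geq0$ and \eqref{eq:h} in the last line. The function $f$ is convex, being a positive combination of $t^{-1},1,t,t^2$. Moreover
\[
f'(h)=4h(d-1+\lambda)-\frac{2\lambda(1+h^2)}h>0,
\]
because $h>1$. Since $f(c)+f(c')\geq2f(h)+f'(h)(c+c'-H)$, the claim follows.

\medskip
\emph{Step 3.} By Step 2 we have $\tau>1$ and $1-c'/c>2-\tau\geq0$. Then \eqref{eq:step1} yields $\tau\rho<1$, which is equivalent to
\begin{align*}
N&>d\tau+4h^2\,\frac{(d+1)\tau-1}{\tau^2}\\
&=2d+(2d+1)h^2+(2-\tau)\left(h^2\,\frac{(2d+1)\tau-2}{\tau^2}-d\right).
\end{align*}
The last term is nonnegative, since $h>1$ and
\[
(2d+1)\tau-2-d\tau^2=(2-\tau)(d\tau-1)\geq0.
\]
This contradicts \eqref{eq:h}.
\end{proof}

\begin{teo}\label{teo:stable}
Let $\Sigma$ be a stable hypersurface of $\K P^n$, $n\geq3$, with $H>H_*$. Then $\Sigma$ is immersed onto an open subset of a geodesic sphere, and its normal points away from the center.
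\end{teo}

\begin{proof}
By Lemma \ref{lema:large} and Proposition \ref{prop:two}, we can apply Proposition \ref{prop:one}.
\end{proof}

If $\Sigma$ is closed, the immersion is a covering of a simply connected sphere, and hence a diffeomorphism. The case $H<-H_*$ follows by reversing the normal. Together with Subsection \ref{subsec:tubes}, this proves the second theorem of the introduction.

\section{Isoperimetric regions in $\C P^n$ and $\HH P^n$}

\subsection{A comparison for the profile}
Let $V(r)$, $P(r)$, $H(r)$ be the volume, the perimeter and the mean curvature of $\mathbb B_r$. Then $V'=P$, $P'=HP$ and $H'=-W(H)$. Let $r_0$ be the radius with $H(r_0)=0$, and define $G\colon[0,\infty)\to[0,\infty)$ by
\[
G(H(r))=\frac{V(r_0)-V(r)}{P(r)},\qquad0<r\leq r_0.
\]
This function is increasing. Indeed, it solves the Cauchy problem
\begin{equation}\label{eq:G}
G'(H)=\frac{1+HG(H)}{W(H)},\qquad G(0)=0.
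\end{equation}

\begin{prop}\label{prop:comparison}
If $v_0<\frac12$ and $\mathcal I'_+(v_0)\leq H_*$, then
\[
v_0+\mathcal I(v_0)\,G(H_*)\geq\frac12.
\]
\end{prop}

\begin{proof}
On $[v_0,\frac12)$ we have $0<\mathcal I'_+\leq H_*$, by strict concavity and symmetry. Since $H_*^2<q(q+1)$, Proposition \ref{prop:profile} and Corollary \ref{cor:W} give
\[
\mathcal I\,\mathcal I''\leq-W(\mathcal I')
\]
almost everywhere on this interval. Consider
\[
g(v)=v+\mathcal I(v)\,G(\mathcal I'_+(v)).
\]
This function is right continuous and locally of bounded variation. By \eqref{eq:G}, almost everywhere
\[
g'=\left(1+\mathcal I'G(\mathcal I')\right)\left(1+\frac{\mathcal I\,\mathcal I''}{W(\mathcal I')}\right)\leq0.
\]
The singular part of its derivative is also nonpositive, since $\mathcal I$ is concave and $G$ is increasing. Hence $g(v_0)\geq g(v)\geq v$ for all $v\in[v_0,\frac12)$, and the result follows.
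\end{proof}

\begin{lema}\label{lema:numbers}
If $n\geq3$ and $v\leq0.23$, then $\mathcal I(v)\,G(H_*)<0.27$.
\end{lema}

\begin{proof}
In terms of $z=q\cot^2r$, which is at least $d-1$ for $r\leq r_0$, equations \eqref{eq:tubes} read
\[
H(r)^2=\frac{q(z-d+1)^2}z,\qquad W=q+z+(d-1)\Big(1+\frac qz\Big).
\]

Let first $\K=\C$. Then $q=2n-1$, $V=\sin^{2n}r$ and $P=2nV\cot r$. We have $H_*^2\leq\frac45q$, which is smaller than the value of $H(r)^2$ at $z=2.38$. Evaluating $G$ there gives
\[
G(H_*)\leq\frac1{2n}\sqrt{\frac q{2.38}}\left(\Big(1+\frac{1.38}{2n}\Big)^n-1\right)\leq\frac1{2n}\sqrt{\frac q{2.38}},
\]
because $e^{0.69}<2$. The perimeter of balls increases up to the volume $V(r_0)\geq\frac12$. Comparing with the ball of volume $0.23>e^{-1.47}$, we get
\[
\mathcal I(v)\leq2n\cdot0.23\,\sqrt{e^{1.47/n}-1}.
\]
Since $e^t-1\leq2t/(2-t)$ for $0\leq t<2$,
\[
q\left(e^{1.47/n}-1\right)\leq\frac{2.94\,(2n-1)}{2n-1.47}<3.25,\qquad n\geq3.
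\]
Therefore $\mathcal I(v)G(H_*)\leq0.23\sqrt{3.25/2.38}<0.269$.

Let now $\K=\HH$. Then $q=4n-1$ and $H_*^2\leq\frac49q$. For $0\leq H\leq H_*$ we have $3\leq z\leq4.4$, and thus $W(H)\geq W_0:=1.68\,(q+3)$. By \eqref{eq:G},
\[
G(H_*)\leq\frac{H_*}{W_0}\exp\left(\frac{H_*^2}{2W_0}\right)\leq0.454\,\frac{\sqrt q}{q+3}.
\]
The perimeter $P(r)=\frac12(q+1)(q+3)\sin^qr\cos^3r$ is largest at $\cos^2r=3/(q+3)$. The inequality $\log(1+t)\geq2t/(2+t)$ gives $(1+3/q)^{q/2+3/4}\geq e^{3/2}$, so
\[
\mathcal I(v)\leq\frac{3^{3/2}e^{-3/2}}2\,\frac{q+1}{\sqrt{q+3}}\Big(1+\frac3q\Big)^{3/4}.
\]
Hence $\mathcal I(v)G(H_*)\leq0.264\,(1+1/q)(1+3/q)^{-3/4}\leq0.264$.
\end{proof}

\subsection{The isoperimetric inequality}
We can now prove the first theorem of the introduction.

\begin{teo}\label{teo:main}
Let $n\geq3$. The isoperimetric regions of $\K P^n$ with volume $v\leq0.23$ are the geodesic balls. Those with volume $v\geq0.77$ are the tubes around hyperplanes.
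\end{teo}

\begin{proof}
Let $\Omega$ be an isoperimetric region of volume $v\leq0.23$. By Proposition \ref{prop:comparison} and Lemma \ref{lema:numbers} we have $\mathcal I'_+(v)>H_*$. By Proposition \ref{prop:profile}, the regular part of $\partial\Omega$ is a stable hypersurface with $H>H_*$. Theorem \ref{teo:stable} shows that it lies in a geodesic sphere. Since $\Omega$ has no perimeter outside this sphere, it is one of the two components of its complement, up to a null set. The outer normal points away from the center, so $\Omega$ is the ball.

The second statement follows by taking complements.
\end{proof}

\begin{ob}
Consider the ball and the tube around $\C P^1$ that have volume $3e^{-2}=0.406\ldots$ in $\C P^n$. As $n\to\infty$, their perimeters divided by $\sqrt{2n}$ converge respectively to
\[
3e^{-2}\sqrt{4-2\log3}=0.545\ldots\qquad\mbox{and}\qquad4e^{-2}=0.541\ldots
\]
Thus the best constant in Theorem \ref{teo:main} that is valid for all $\C P^n$, $n\geq3$, lies between $0.23$ and $0.41$.
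\end{ob}

\subsection{The volume of tubes}
Finally we return to the question raised by \eqref{eq:tube}. No regularity of the set is needed, and the radius need not be small.

\begin{cor}\label{cor:tubes}
Let $n\geq3$, and let $A\subset\K P^n$ be a closed set with $\vol(A)=\vol(\mathbb B_r)>0$. If $t\geq0$ and $\vol(\mathbb B_{r+t})\leq0.23$, then
\[
\vol(A_t)\geq\vol(\mathbb B_{r+t}).
\]
\end{cor}

\begin{proof}
We may assume that $\vol(A_t)\leq0.23$. For $0\leq s\leq t$, define $R(s)$ by $V(R(s))=\vol(A_s)$. By the coarea formula, $\vol(A_s)$ is absolutely continuous in $s$, and its derivative is the perimeter of $A_s$ for almost every $s$. By Theorem \ref{teo:main}, this perimeter is at least $P(R(s))$. Hence $R'\geq1$ almost everywhere, and $R(t)\geq r+t$.
\end{proof}

\end{document}
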